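# Simplicial arrangements of rank at least nine, and arrangements with congruent chambers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the real simplicial hyperplane arrangements of rank $d\ge 9$. Up to linear isomorphism, the irreducible ones are the braid arrangement and the $d+1$ arrangements between $D_d$ and $B_d$. The bound on the rank is sharp. The same method shows, in every dimension, that a central arrangement whose chambers are all congruent is a Coxeter arrangement. This solves a problem of Klivans and Swartz.

## 1. Introduction

All arrangements in this paper are finite, real and central.

Klivans and Swartz [KS] proved that the characteristic polynomial of an arrangement gives the average projection volumes of its chambers. If the chambers are congruent, it therefore gives the projection volumes of each chamber. They asked whether any arrangement other than a Coxeter arrangement has congruent chambers [KS, Problem 13]. Ehrenborg, Klivans and Reading [EKR] showed that there is none in $\mathbb R^3$ and left higher dimensions open.

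Every essential arrangement has a simplicial chamber [Sh], so this is a question about *simplicial* arrangements, in which every chamber is a simplicial cone. These were introduced by Melchior [M], and they are the setting of Deligne's $K(\pi,1)$ theorem [D]. Their classification is a long-standing problem. In rank three there is Grünbaum's catalogue [G], to which examples are still being added [Si]. In rank four, Grünbaum and Shephard [GS] conjectured that there are finitely many irreducible examples.

The strongest known results assume additional structure. Cuntz and Heckenberger [CH] classified the *crystallographic* simplicial arrangements, with computer assistance. Cuntz and Mücksch [CM] classified the *supersolvable* ones. To our knowledge, no unconditional classification or finiteness theorem was known in any rank greater than two.

Let $\mathcal A(A_d)$ be the essential braid arrangement of rank $d$. For $0\le k\le d$, let $\mathcal A_d^k$ consist of the hyperplanes
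$$y_i=\pm y_j\quad(1\le i<j\le d),\qquad y_i=0\quad(1\le i\le k).$$
Thus $\mathcal A_d^0$ has type $D_d$ and $\mathcal A_d^d$ has type $B_d$. Each $\mathcal A_d^k$ is a restriction of the arrangement of type $D_{d+k}$, so it is simplicial.

**Theorem A.** *Every irreducible simplicial arrangement of rank $d\ge9$ is linearly isomorphic to exactly one of $\mathcal A(A_d),\mathcal A_d^0,\dots,\mathcal A_d^d$.*

In particular, every such arrangement is crystallographic and is a restriction of a Coxeter arrangement. The arrangement $E_8$ shows that the statement fails in rank eight. We do not classify ranks three to eight, but the next two theorems hold in all ranks.

**Theorem B.** *If all chambers of a central arrangement in Euclidean space are congruent, then it is the arrangement of mirrors of a finite reflection group.*

The *Coxeter graph* of a simplicial chamber has its walls as nodes. Two walls are joined by an edge labelled $m$ if their intersection lies on $m\ge3$ hyperplanes [CM].

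**Theorem C.** *Every hyperplane $H$ of an irreducible simplicial arrangement of rank $d$ is a wall of a chamber whose Coxeter graph, without its labels, is one of the trees $A_d,D_d,E_6,E_7,E_8$. Moreover, the chamber can be chosen so that all edges not containing $H$ have label $3$, and $H$ is the branch node if there is one.*

We study convex hulls of "layers" of normal vectors (Section 2). An extremal argument, in the spirit of Kelly's proof of the Sylvester–Gallai theorem and of [Sh], gives a ray at which the arrangement is locally a product of at most three braid arrangements (Section 3). This leads to Theorem B (Section 4). It also gives coordinates in which, for $d\ge9$, all hyperplanes can be determined (Sections 5 and 6). We use no computer calculation and no earlier classification.

## 2. Layers

Let $\mathcal A$ be an essential simplicial arrangement in $V$. A *root* is any nonzero linear form whose kernel belongs to $\mathcal A$. Roots are counted and listed up to scalar multiples. A *flat* is a subspace of $V^*$ spanned by roots, and its rank is its dimension. A nonzero $v\in V$ is a *ray* if its annihilator $v^\perp$ is a flat.

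The roots in a flat $Z$ define a simplicial arrangement in $Z^*$, a localization of $\mathcal A$. The nonzero images of roots in $V^*/Z$ also define a simplicial arrangement, a restriction of $\mathcal A$. So everything below applies to flats and their quotients.

Write $Z=Z_1\times\dots\times Z_k$ if $Z$ is the direct sum of the flats $Z_i$ and each root of $Z$ lies in some $Z_i$. A nonzero flat with no nontrivial such decomposition is *irreducible*. A flat is *braid* if it has a basis $(f_i)$ such that its roots are exactly the $f_i$ and the $f_i-f_j$.

A *simple system* is a set of inward roots for the walls of a chamber. Every root is, up to sign, a nonnegative combination of them. A subset of a simple system is a simple system of its span, and the remaining roots give a simple system of the quotient. Two simple roots are adjacent in the Coxeter graph exactly when their span contains a third root.

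Let $Z$ be a flat and $\beta\notin Z$ a root. The *layer* over $Z$ through $\beta$ is the finite set of roots in $\beta+Z$. Denote its convex hull by $P(Z,\beta)$. We call this polytope, and any translate of it, a *layer polytope over $Z$*. It is *full* if its dimension is $\dim Z$. Normal cones are inner normal cones in $Z^*$.

**Lemma 1.** *Let $P=P(Z,\beta)$.*

*(a) For each simple system $B$ of $Z$ there is a vertex $p$ of $P$ such that $B\cup\{p\}$ is a simple system of $Z+\mathbb R\beta$ and $P\subset p+\operatorname{cone}B$. The node $p$ is adjacent to $\gamma\in B$ exactly when $P$ has an edge at $p$ in direction $\gamma$. The normal cone of each vertex is a union of closed chambers of $Z$, and all edges of $P$ are parallel to roots.*

*(b) If $Z=Z_1\times\dots\times Z_k$, then $P=\beta+P_1+\dots+P_k$, where $P_i\subset Z_i$ is a layer polytope over $Z_i$ containing $0$.*

*Proof.* (a) Work in $Z+\mathbb R\beta$, and let $v$ be the ray with $v^\perp=Z$ and $\beta(v)=1$. The chamber at $v$ determined by $B$ has exactly one further simple root, which we scale to a point $p$ of the layer. All points of the layer are positive on this chamber, so they lie in $p+\operatorname{cone}B$. The other assertions follow.

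(b) Crossing a wall belonging to $Z_j$ changes $p$ by a multiple of the root of that wall. Hence the $Z_i$-component of $p-\beta$ depends only on the chamber of $Z_i$. These chambers can be chosen independently, so $P$ is a product. The layer over $Z_i$ through any vertex of $P$ has a translate of $P_i$ as its convex hull. ∎

Parts (a) and (b) of the next lemma are in [CM, §3]. We include short proofs.

**Lemma 2.**

*(a) The graph of a simple system is connected if and only if the flat it spans is irreducible.*

*(b) Nonzero quotients of an irreducible flat are irreducible.*

*(c) The roots of an irreducible flat cannot be covered by two proper subspaces.*

*(d) If the $Z_i$ in Lemma 1(b) are irreducible, each $P_i$ is a point or is full. The flat $Z+\mathbb R\beta$ is irreducible exactly when all the $P_i$ are full.*

*Proof.* (a) A reducible flat clearly has a disconnected graph. Conversely, suppose the simple system is $I\sqcup J$, with no edges between the parts, and that some root has support meeting both. Choose one with minimal support, and pass to the span of that support. We may assume $|I|\ge2$. Take $\alpha\in I$. By minimality, the other simple roots span $\operatorname{span}(I\setminus\alpha)\times\operatorname{span}J$. The layer polytope through $\alpha$ has $\alpha$ as a vertex and has a nontrivial $J$-factor. Thus $\alpha+\gamma$ is a root for some nonzero $\gamma\in\operatorname{span}J$, contradicting minimality.

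(b) It suffices to divide by one root $\alpha$, which we include in a simple system. Other simple roots that are adjacent stay adjacent in the quotient. If $\beta,\gamma$ are nonadjacent neighbours of $\alpha$, then $P(\mathbb R\beta\times\mathbb R\gamma,\alpha)$ is a parallelogram. Its fourth vertex makes $\beta$ and $\gamma$ adjacent in the quotient. So the graph stays connected.

(c) If the two subspaces share a root, divide by it and use (b) and induction. Otherwise, a root in one and a root in the other span no third root, contradicting (a).

(d) Suppose $P_i$ is not a point, and let $p$ be a vertex of $P$. An edge at $p$ gives roots $p,\ p+\gamma,\ \gamma$ with $\gamma\in Z_i$. Hence $Z_i+\mathbb Rp$ is irreducible. Its roots are covered by $Z_i$ and the span of the layer through $p$, so $P_i$ is full by (c). If this holds for all $i$, then $Z+\mathbb R\beta$ is irreducible. If some $P_i$ is a point, then $Z_i$ splits off as a factor. ∎

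Call a layer polytope *complete* if the difference of any two distinct vertices is a root. The sum of two positive-dimensional factors in Lemma 1(b) is never complete.

**Lemma 3.** *In Lemma 1(b), with factors not necessarily irreducible:*

*(a) if $k=2$, then $P_1$ or $P_2$ is complete;*

*(b) if $k=3$, then some $P_i$ has dimension at most one.*

*Proof.* Consider a set of vertices of $P$ whose differences span a subspace containing no root. We claim it is affinely independent. Let $F$ be its linear span. No root of $F$ lies in $Z$, so the ray $v$ in the proof of Lemma 1 determines a chamber of $F$. The positive roots of that chamber are the positive multiples of the layer points in $F$. They generate a simplicial cone, and our vertices span distinct extreme rays of it. This proves the claim.

(a) Two non-root differences, one from each factor, would give a parallelogram contradicting the claim.

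(b) Otherwise choose three affinely independent vertices in each factor, say $p_i$, $q_i$ and $r_i$ with $i\in\mathbb Z/3$. The six vertices
$$A_i=\beta+p_i+q_i+r_i,\qquad B_i=\beta+p_i+q_{i+1}+r_{i+2}$$
satisfy $\sum A_i=\sum B_i$. A combination $\sum(a_iA_i+b_iB_i)$ with coefficient sum zero has components
$$\sum(a_i+b_i)p_i,\qquad \sum(a_i+b_{i-1})q_i,\qquad\sum(a_i+b_{i-2})r_i.$$
If two of these vanish, then $b_i=-a_i$ is independent of $i$, and the third vanishes too. So no such combination is a root, contradicting the claim. ∎

**Lemma 4.** *Let $P$ be a full complete layer polytope over an irreducible flat $Z$.*

*(a) For each vertex $p$ there is a ray $u$ of $Z$ such that the closed chambers in the normal cone of $p$ are exactly those containing $u$. The flat $u^\perp$ is irreducible or zero. The vectors $q-p$, with $q$ a neighbour of $p$, are the vertices of a complete layer polytope over $u^\perp$.*

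*(b) Every Coxeter graph of $Z$ is a path.*

*(c) If $P$ is a simplex, then $Z$ is braid.*

*Proof.* (a) Let $D$ be a chamber in the normal cone $\mathcal N$ of $p$, with simple system $B$. By completeness, all interior points of $D$ order the vertices in the same way, say $p=p_1<p_2<\cdots$.

By Lemma 2, the node $p$ has a neighbour $\gamma\in B$. So $P$ has an edge $[p,q]$ in direction $\gamma$. For $y$ in the facet $\gamma=0$ of $D$ we have $y(p)\le y(p_2)\le y(q)=y(p)$. It follows that $q=p_2$. In particular, $\gamma$ is unique.

This facet lies in $\partial\mathcal N$. The opposite ray $u$ of $D$ satisfies $u(p)<u(p_2)\le u(p_j)$ for $j\ge2$, so it is interior to $\mathcal N$. Crossing a facet inside $\mathcal N$ therefore preserves $u$. Hence $\mathcal N$ is the union of the closed chambers containing $u$.

Every neighbour $q$ of $p$ occurs as $p_2$ for some $D$, so $u(q-p)$ is independent of $q$. The vectors $q-p$ are the simple roots opposite $u$. By Lemma 1(a), they are the vertices of a layer polytope over $u^\perp$. This polytope is complete, and it is full by Lemma 2(d). So $u^\perp$ has at most one factor.

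(b) By (a), the uniqueness of $\gamma$ and induction, the graph of $B\cup\{p\}$ is a path with end $p$.

(c) Let $r=\dim Z$. By (a) and induction, $Z$ has $(r+1)\,r!$ chambers. The edge directions of $P$ already form a braid arrangement with that many chambers, so there are no further roots. ∎

## 3. Extreme rays

Assume that $\mathcal A$ is irreducible of rank $d\ge2$. For a root $\alpha$, let $\mathcal R(\alpha)$ be the convex hull of the finitely many rays $v$ with $\alpha(v)=1$.

**Proposition 5.** *Let $v$ be a vertex of $\mathcal R(\alpha)$. Put $Z=v^\perp$ and $P=P(Z,\alpha)$. Then $\alpha$ is a vertex of $P$. Suitably scaled, the edge directions at $\alpha$ form a basis $(f_i)$ of $Z$. This basis splits into classes, called* legs, *such that the roots of $Z$ are exactly the $f_i$ and the $f_i-f_j$ with $f_i,f_j$ in the same leg.*

*Proof.* Identify $Z^*$ with $\ker\alpha$, and let
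$$\mathcal N=\{w\in\ker\alpha:\gamma(w)\ge0\text{ for all }\gamma\in P\}$$
be the normal cone of $P$ at $\alpha$. If a ray $w$ of $Z$ is not in $\mathcal N$, some root of the layer vanishes at a point $v+tw$ with $t>0$. That point is a ray of $\mathcal A$. Since $v$ is a vertex of $\mathcal R(\alpha)$, this cannot happen for both $w$ and $-w$. Hence
$$\text{every ray of }Z\text{ lies in }\mathcal N\cup-\mathcal N.\tag{1}$$
Thus $\mathcal N$ spans $Z^*$, and $\alpha$ is a vertex. Since $P$ is full, we can choose a basis $(f_i)$ of $Z$ among the edge directions at $\alpha$.

Suppose a root $\gamma=\sum\gamma_if_i$ has $\gamma_i\gamma_j>0$ for some $i\ne j$. Consider a ray given by $\gamma=0$ and $f_k=0$ for all $k\ne i,j$. On it, $f_i$ and $f_j$ have opposite signs, contradicting (1). So every root of $Z$ has the form $f_i$ or $f_i-gf_j$ with $g>0$. There is no further edge direction at $\alpha$, since it would make some $f_i$ a positive combination of two other edge directions.

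For a given pair $i,j$ there is at most one value of $g$. Otherwise, take a chamber of $\operatorname{span}(f_i,f_j)$ in the positive quadrant, between two consecutive such roots. By Lemma 1(a), it gives a simple system of the irreducible flat $\operatorname{span}(\alpha,f_i,f_j)$ in which $\alpha$ is isolated. This contradicts Lemma 2(a).

Finally, suppose after rescaling that $f_i-f_j$ and $f_j-f_k$ are roots, with $i,j,k$ distinct. The layer over $\operatorname{span}(f_i,f_j)$ through $f_k$ consists of $f_k$, $f_k-f_j$ and at most one point $f_k-gf_i$. The third point exists by Lemma 2(d). Since edges are parallel to roots, $g=1$. So the basis splits into classes as stated, and each class can be scaled consistently. ∎

Consider any simple system consisting of $\alpha$ and roots of $Z$. In each leg it consists, after renumbering, of $f_1-f_2,\dots,f_{n-1}-f_n,f_n$. Of these, only $f_n$ is adjacent to $\alpha$. Consequently:

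> $(*)$ Its graph is a tree, formed by joining $\alpha$ to one end of a path for each leg. The edges within these paths have label $3$.

Write $P=\alpha+\sum P_i$, with one full factor for each leg. If $P_i$ is complete, its nonzero vertices are roots in the cone generated by its leg, and their differences are roots. So $P_i$ is a simplex $\operatorname{conv}(0,\lambda f_1,\dots,\lambda f_n)$.

**Proposition 6.** *There are at most three legs. If there are two, at least one $P_i$ is a simplex. If there are three, all are simplices, and their numbers of vertices $n_1\le n_2\le n_3$ satisfy $n_1=2$, $n_2\le3$ and $n_1+n_2+n_3=d+2$.*

*Proof.* Everything except $n_2\le3$ follows from Lemma 3 and counting dimensions.

With three legs, identify $V^*$ with the triples in $\mathbb R^{n_1}\oplus\mathbb R^{n_2}\oplus\mathbb R^{n_3}$ having equal coordinate sums, and $P$ with the product of the standard simplices. Every root is then, up to scaling, nonnegative or a difference of two unit vectors in the same block.

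Suppose $n_2\ge4$. Choose a pair $U$ of coordinates in the second block and a pair $W$ in the third. Let $a,b$ be the corresponding difference roots, and let $Y$ be the flat on which these four coordinates vanish. By Lemma 2(d), $Y$ is irreducible. It has a corank-one flat with three factors, so one of its graphs is not a path.

The flat on which the sums over $U$ and $W$ vanish is $Y\times\mathbb Ra\times\mathbb Rb$. Take the layer over it through a vertex of $P$ that uses a coordinate of $U$ and a coordinate of $W$. Its polytope has three nontrivial factors. By Lemma 3(a), the $Y$-factor is complete. This contradicts Lemma 4(b). ∎

## 4. Proof of Theorem B

We may assume that $\mathcal A$ is essential. It then has a simplicial chamber [Sh], so it is simplicial.

**Step 1: reduction to the irreducible case.** Let $V=\bigoplus V_i$ be the decomposition into irreducible arrangements. It is not yet known to be orthogonal. For a chamber $C=\sum C_i$, let $\rho(C)=\sum\rho(C_i)$ be the sum of its unit extreme rays. By congruence, $|\sum\pm\rho(C_i)|^2$ is independent of the signs. Hence $\rho(C_i)\perp\rho(C_j)$ for $i\ne j$.

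As $C_i$ varies, the vectors $\rho(C_i)$ span $V_i$. Indeed, any nonzero form on $V_i$ is a nonnegative combination of a suitably signed basis of roots, and so is positive on some chamber. Thus the $V_i$ are orthogonal.

View the Gram matrix of the unit extreme rays as an edge-weighted graph. Cancelling its connected components shows that the chambers in each $V_i$ are congruent. So we may assume that $\mathcal A$ is irreducible, of rank at least two.

**Step 2: flips.** For a chamber with unit extreme rays $v_i$, use the dual basis $\alpha_i$ as simple system. To *flip at $a$* is to cross the wall $\alpha_a=0$, keeping the labels of the shared rays. All chambers have the same $|\det(v_i)|$, so the new ray is $-v_a+\sum_{i\neq a} c_{ai}v_i$. Therefore
$$\alpha_a'=-\alpha_a,\qquad \alpha_i'=\alpha_i+c_{ai}\alpha_a\quad(i\ne a).$$
Here $c_{ai}>0$ if $i$ is adjacent to $a$, and $c_{ai}=0$ otherwise. By Lemma 2(a) in rank three, the flip can change adjacency only between two neighbours of $a$.

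**Step 3: nonadjacent simple roots are orthogonal.** Let $a,b$ be nonadjacent. By Lemma 1(b), the four chambers around their common face have simple roots $\pm\alpha_a$, $\pm\alpha_b$ and
$$\alpha_i+\varepsilon c_{ai}\alpha_a+\delta c_{bi}\alpha_b\qquad(i\ne a,b),$$
where $\varepsilon,\delta\in\{0,1\}$. The sum of the squared lengths is the same for all four chambers. Taking the alternating sum gives
$$\langle\alpha_a,\alpha_b\rangle\sum_{i\ne a,b} c_{ai}c_{bi}=0.$$
This proves orthogonality at graph distance two.

We continue by induction on the distance, for all chambers at once. Let $a,i,\dots,b$ be a shortest path of length at least three. Both before and after flipping at $a$, the nodes $i$ and $b$ are nonadjacent and joined by a shorter path. So $\alpha_b$ is orthogonal to $\alpha_i$ and to $\alpha_i+c_{ai}\alpha_a$, and hence to $\alpha_a$.

**Step 4: every graph is a tree.** Minimize $\alpha(v)/(|\alpha||v|)$ over all roots $\alpha$ and rays $v$ with $\alpha(v)>0$. For any minimizing pair, $v/\alpha(v)$ has maximal norm in $\mathcal R(\alpha)$, so it is a vertex. By Proposition 5 and Lemma 1(a), the pair consists of an extreme ray and the opposite simple root of some chamber.

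By congruence, every chamber has an extreme ray and opposite simple root attaining this minimum. By $(*)$, every graph is a tree. Two neighbours of a node in a tree are nonadjacent, so flips preserve the graph on the labelled nodes.

**Step 5: every flip is a reflection.** Consider all labelled chambers obtained from a fixed one by flips. Call a node *good* if, in all of them, the flip at that node is the orthogonal reflection.

For the neighbours $i$ of a node $a$, put $g_i=-\langle\alpha_a,\alpha_i\rangle$ and $\ell_i=|\alpha_i|^2$. Use primes for the values after flipping at $a$. The flip is the reflection exactly when $g_i'=g_i$ for all these $i$. It preserves the components of the $\alpha_i$ orthogonal to $\alpha_a$, so Step 3 gives
$$g_i+g_i'=c_{ai}|\alpha_a|^2>0,\qquad \ell_i'-\ell_i=\frac{(g_i')^2-g_i^2}{|\alpha_a|^2},\qquad g_i'g_j'=g_ig_j\quad(i\ne j).\tag{2}$$
All other Gram entries are unchanged. By congruence, $(g_i')$ is a permutation of $(g_i)$, and $(\ell_i')$ is a permutation of $(\ell_i)$. In particular, leaves are good.

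Suppose $a$ has at least three neighbours $i,j,k$. If $g_i=0$, then (2) gives successively $g_i'>0$, $g_j'=g_k'=0$ and $g_jg_k>0$, contradicting $g_jg_k=g_j'g_k'$. So all $g_i$ are nonzero. The product relations now give $(g_i')^2=g_i^2$, and thus $g_i'=g_i$. Hence $a$ is good.

Suppose $a$ has exactly two neighbours $i,j$, that $i$ is good, and that some flip at $a$ is not a reflection. By (2), this flip exchanges both $g_i,g_j$ and $\ell_i,\ell_j$. So it changes the dihedral angle $\theta$ between the walls $a,i$ into a different angle $\theta'$, which equals the old angle between $a,j$. Since $\alpha_i\perp\alpha_j$ and $\alpha_a$ is not in their span, $\cos^2\theta+\cos^2\theta'<1$. Hence $\theta+\theta'>\pi/2$.

Now consider the $2m$ sectors around the face $\alpha_a=\alpha_i=0$, where $m\ge3$. Their walls are labelled alternately $a$ and $i$, and the two angles at each $i$-wall are equal. If $m$ is odd, the antipodal map exchanges the two kinds of wall, so $\theta=\theta'$. If $m$ is even, four consecutive sectors give $2\theta+2\theta'\le\pi$. Both are contradictions, so $a$ is good.

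Since the graph is a tree, it follows that all nodes are good.

**Conclusion.** The neighbours of any chamber are its mirror images in its walls. Hence an orthogonal map taking one chamber to a chamber permutes all chambers. This applies to the reflection in each hyperplane of $\mathcal A$. The unit normals therefore form a root system, and $\mathcal A$ is a Coxeter arrangement. ∎

## 5. Frames

In this section $\mathcal A$ is irreducible and simplicial. A *frame* is a decomposition $V^*=Z_0\oplus\mathbb R^N$, with $Z_0$ a flat, together with a partition of $N$ into nonempty *tails*. Writing elements as $h+x$, we require:

- There is $h\in Z_0$ such that $h+e_i$ is a root for all $i\in N$.
- If $i\ne j$ lie in the same tail, then $e_i-e_j$ is a root. Its multiples are called *differences*.
- Every other root is *definite*, meaning that $x\ge0$ or $x\le0$.

A *single frame* has one tail. A *double frame of type $(k,m)$* has $Z_0=0$ and two tails $I,J$ of sizes $k,m$. A double frame gives a single frame on either tail, by putting the other tail into $Z_0$.

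For $S\subset N$, write $x_S$ for the restriction of $x$ and $x(S)=\sum_{i\in S}x_i$. Put $Y_S=Z_0\oplus\mathbb R^S$. For $S$ within a tail, let $K_S$ be the span of the differences supported in $S$.

In a single frame, for $S\ne N$, the hyperplane $x(N\setminus S)=0$ is the flat $Y_S\times K_{N\setminus S}$. By Lemma 1(b), the layer $x(N\setminus S)=1$ has convex hull
$$P_S+\operatorname{conv}(e_j:j\notin S),\qquad P_S\subset Y_S.\tag{3}$$
Write $P_0$ for $P_\varnothing$. It is full, and for every $i$ it is the convex hull of
$$\Pi_i=\{h\in Z_0:h+e_i\text{ is a root}\}.$$
In a double frame, let $T\subset\mathbb R^J$ denote the polytope $P_0$ for the tail $I$. It lies in the nonnegative orthant and contains $0$.

In both kinds of frame, $Y_S$ is irreducible for $S\neq\varnothing$. For single frames this follows from Lemma 2(d). For double frames, take any $i\in I$ and $j\in J$. A chain of differences ending in $e_i$, together with one ending in $e_j$, forms a simple system. The only possible edge between the chains joins $e_i$ to $e_j$. So $\operatorname{span}(e_i,e_j)$ is irreducible, and the assertion follows.

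The *support* of $h+x$ means the support of $x$. A single frame is *thin* if all definite roots have support of size at most one.

**Lemma 7.** *In a single frame that is not thin, every pair $\{i,j\}$ is the support of a definite root.*

*Proof.* Suppose a definite root involves $i$ and another index. Then $P_{\{i\}}$ has a vertex with $x_i>0$. By (3), every pair containing $i$ is the support of a definite root. Now repeat with any other index in place of $i$. ∎

**Lemma 8.** *Let $\mathbb Ra\times\mathbb Rb$ be a flat in an irreducible simplicial arrangement of rank four. Let $v$ be a vertex of $\mathcal R(b)$ for the restriction to $\ker a$. Then there is a root $\beta$ with $\beta(v)=0$ such that $P(\mathbb Ra\times\mathbb Rb,\beta)$ is a parallelogram.*

*Proof.* Let $X=v^\perp$, a flat of rank three containing $a$. By Proposition 5, $X/\mathbb Ra$ has roots $f_1,f_2$ and at most one more. Moreover, $b+c_if_i$ is a root of the restriction for some $c_i>0$.

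Let $L_i\subset X$ be the rank-two flat over $\mathbb Rf_i$. The layer polytope of $L_i+\mathbb Rb$ over $\mathbb Ra\times\mathbb Rb$ then has a nontrivial $b$-factor. So it suffices to show that $L_1$ or $L_2$ is irreducible.

Suppose neither is. The restriction has a simple system consisting of $b$ and two roots of $X/\mathbb Ra$. It lifts to a simple system consisting of $a$, $b$ and two roots of $X$. Its graph is connected, so $a$ lies in an irreducible rank-two flat $L_3\subset X$. Thus $X/\mathbb Ra$ has three roots and is irreducible. The factor of $X$ containing $a$ has rank at least two, so $X$ is irreducible as well. But $X$ has only two roots outside $L_3$, contradicting Lemma 2(c). ∎

The following dichotomy is the main step of the classification.

**Lemma 9.** *Let $U,W\subset N$ be disjoint pairs, and put $S=N\setminus(U\cup W)$. Assume either that the frame is single and not thin, with $|N|\ge5$, or that it is double, with $k,m\ge3$, $U\subset I$ and $W\subset J$. Then one of the following holds.*

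*(i) There is a full complete layer polytope $Q\subset Y_S$ over $Y_S$ with $0\in Q\subset\{x\ge0\}$.*

*(ii) There is a root $z$, supported in $U\cup W$ and with $z(U),z(W)>0$, such that all definite roots with $x_U\ne0$ and $x_W\ne0$ lie in $K_U+K_W+\mathbb Rz$. In the double case, moreover,*
$$T\cap\mathbb R^{J\setminus W}=\operatorname{conv}(0,\lambda e_t:t\in J\setminus W)\quad\text{for some }\lambda>0.$$

*Proof.* Write $U=\{1,2\}$ and $W=\{3,4\}$. Apply Lemma 8 to $Y_{U\cup W}/Z_0$, with $a=e_1-e_2$ and $b=e_3-e_4$. We want the resulting root $\beta$ to be definite. In the double case this is automatic.

In the single case, Lemma 7 gives a root $ce_1+e_3$ of the quotient, with $c>0$. Then $(-1/c,-1/c,1,0)$ is a ray in $\mathcal R(b)$. So some vertex $v$ of $\mathcal R(b)$ has $v_1=v_2<v_4<v_3$. No difference other than $a$ vanishes at this vertex, so it gives a definite $\beta$.

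Take $\beta\ge0$. Both $\beta(U)$ and $\beta(W)$ are positive, since its layer polytope is a parallelogram. Lift the layer to one over $Z_0\times K_U\times K_W$, and let $z$ be a vertex of its polytope. Put $Z=K_U+K_W+\mathbb Rz$.

The subspace $x(U)=x(W)=0$ is the flat $Y_S\times K_U\times K_W$. The layer over it through $z$ consists of nonnegative roots. Its polytope is the sum of $z$, a parallelogram in $K_U\times K_W$, and a polytope $Q\subset Y_S$. By Lemma 3(a), $Q$ is complete. If $Q$ is full, (i) holds.

Otherwise $Q=\{0\}$. Put $\lambda=z(W)/z(U)$ and $\varphi=x(U)-x(W)/\lambda$. Then
$$\ker\varphi=Y_S\times Z.$$
Consider the polytope of the layer $\varphi=1$. By Lemma 1(b), the $S$-coordinates of any vertex and the $(U\cup W)$-coordinates of any vertex occur together in some vertex.

The layer contains $e_i-e_s$ for $i\in U$ and $s\in S$ in the same tail. It also contains $\lambda(e_t-e_j)$ for $j\in W$ and $t\in S$ in the same tail. So among the vertices, entries of both signs occur in each of the two groups of coordinates. Any nonzero part of a vertex, in either group, can therefore be completed to a vertex with entries of both signs. That vertex must be a difference, with one nonzero entry in each group.

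Since $\varphi=1$, the $(U\cup W)$-part of every vertex is some $e_i$ or $-\lambda e_j$. The $S$-part is $0$, some $-e_s$ or some $\lambda e_t$, with indices as above.

Thus $x_U\ge0\ge x_W$ throughout the layer. A definite root with $x_U\ne0$ and $x_W\ne0$ must consequently lie in $\ker\varphi$, and so in $Z$.

In the double case, the same description shows that $e_i+\lambda e_t$ is a root for $i\in U$ and $t\in J\setminus W$. It also shows that $x(J\setminus W)\le\lambda$ on the layer. This gives the stated face of $T$. ∎

**Lemma 10.** *Suppose an irreducible flat $\mathbb R^S$, with $|S|\ge3$, carries a single frame with $Z_0=0$. Let $Q$ be a full complete layer polytope over it, with $0\in Q\subset\{x\ge0\}$. Then every face $Q\cap\mathbb R^{\{s,t\}}$ is a triangle $\operatorname{conv}(0,\lambda e_s,\lambda e_t)$, and $\mathbb R^{\{s,t\}}$ is braid.*

*Proof.* The normal cone of $0$ contains the positive orthant. The ray $u$ of Lemma 4(a) belongs to every closed chamber in that orthant, so $u=(1,\dots,1)$ up to scaling. Hence the neighbours of $0$ are the points $\lambda e_s$, for a common $\lambda$.

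A vertex $w$ cannot have support $\{s,t\}$, because $w-\lambda e_r$ would not be a root for $r\ne s,t$. So the face is the stated triangle, and Lemma 4(c) applies to it. ∎

Call a single frame *signed* if its definite roots with support of size at least two are exactly the $e_i+e_j$, and $P_0=-P_0$.

**Proposition 11.** *Suppose a single frame has $|N|\ge7$, or has $|N|=6$ and $Z_0$ has at least two factors. Then it is thin, or it becomes signed after replacing each $e_i$ by $e_i+h_0$, for a fixed $h_0\in Z_0$.*

*Proof.* Assume it is not thin. We first exclude alternative (i) of Lemma 9, for all $U,W$.

If $|N|\ge7$, the image of $Q$ in $Y_S/Z_0$ satisfies the hypotheses of Lemma 10. The conclusion of that lemma contradicts Lemma 7. In the other case, $Y_S$ has the corank-one flat $Z_0\times K_S$, with at least three factors. This contradicts Lemma 4(b).

So (ii) always holds. No definite root can involve three indices $i,j,s$, since we may choose $i\in U$, $j\in W$ and $s\in S$. By (ii) and Lemma 7, there is exactly one definite root with support $\{i,j\}$. Write it as
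$$h_{ij}+c_{ij}e_i+(1-c_{ij})e_j.$$
By (ii), the pair $(h_{ij},c_{ij})$ is constant on each $U\times W$. Changing one index at a time shows that it is the same for all ordered pairs $(i,j)$. As $c_{ji}=1-c_{ij}$, it equals $(h_0,\frac12)$ for some $h_0$. After the stated replacement, these roots are the $e_i+e_j$.

Finally, consider the layer $x_1-x_2=1$ in $Y_{\{1,2\}}$, over $Z_0\times\mathbb R(e_1+e_2)$. By Lemma 1(b), its polytope is a prism. Its end faces are $P_0+e_1$ and $-P_0-e_2$. Hence $P_0=-P_0$. ∎

**Proposition 12.** *If $\mathcal A$ has a double frame of type $(k,m)$, with $2\le k\le m$ and $k+m\ge9$, then it has one of type $(k-1,m+1)$.*

*Proof.* We first show that $T=\operatorname{conv}(0,\lambda e_j:j\in J)$ for some $\lambda>0$.

*Case $k=2$.* Here $m\ge7$, so Proposition 11 applies to the tail $J$. A vertex $w$ of $T$ with at least two nonzero coordinates would give two nonproportional definite roots $e_i+w$, $i\in I$, with the same support in $J$. That is impossible in a thin or signed frame. So the vertices of the full polytope $T$ are $0$ and points $\lambda_je_j$. Its edges are parallel to roots, so the $\lambda_j$ are equal.

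*Case $k\ge3$.* Here $m\ge5$. We claim that every face $T\cap\mathbb R^{\{s,t\}}$ is a triangle $\operatorname{conv}(0,\lambda e_s,\lambda e_t)$. Apply Lemma 9 with $W$ disjoint from $\{s,t\}$. Alternative (ii) gives the claim directly.

In alternative (i), apply Lemma 4(a) at the vertex $0$ of $Q$. The ray $u$ lies in every closed chamber of $Y_S$ in the positive orthant. So it is a multiple of the indicator vector of $I\setminus U$ or of $J\setminus W$. Since $u^\perp$ is irreducible and $|J\setminus W|\ge3$, the first possibility holds and $I\setminus U$ is a singleton. The layer polytope over $u^\perp=\mathbb R^{J\setminus W}$ is, up to translation and scaling, $T\cap\mathbb R^{J\setminus W}$. It is complete by Lemma 4(a), and Lemma 10 proves the claim.

By Lemma 4(c), every $\mathbb R^{\{s,t\}}$ is braid. By Lemma 7, applied inside $\mathbb R^J$, so is $\mathbb R^J$. The edges of $T$ therefore have directions $e_s$ or $e_s-e_t$. An edge leaving $0$ or $\lambda e_s$ must stay in the orthant, so it lies in one of the triangles above. Since the graph of a polytope is connected, $T$ has no other vertices.

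In both cases $T$ is the stated simplex, and $\mathbb R^J$ is braid by Lemma 4(c). Fix $i_0\in I$, and take as the two parts of a new basis
$$\{e_i-e_{i_0}:i\in I\setminus i_0\}\quad\text{and}\quad\{e_{i_0}\}\cup\{e_{i_0}+\lambda e_j:j\in J\}.$$
These are roots. The roots in $K_I\times\mathbb R^J$ are exactly the vectors of the first part and the differences within each part. Every other root is a multiple of a point of $\operatorname{conv}(e_i:i\in I)+T$, so it is definite in the new basis. ∎

**Lemma 13.** *Consider a thin or signed frame with $|N|\ge2$. Let $L$ be the line through two distinct vertices $p,q$ of $P_0$.*

*(a) If the frame is thin or $0\notin L$, then $p-q$ is a root and $L\cap\Pi_i=\{p,q\}$ for all $i$.*

*(b) Otherwise $q=-p$ and $L\cap\Pi_i\subset\{p,0,-p\}$ for all $i$.*

*Proof.* Take any two indices, say $1$ and $2$. Let $F$ be the rank-three flat spanned by $L+e_1$ and $L+e_2$. Its roots are:

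- the $h+e_i$ with $h\in L\cap\Pi_i$ and $i=1,2$;
- $e_1-e_2$, and possibly $p-q$;
- in case (b) only, $e_1+e_2$.

Draw its arrangement in the affine chart $p-q=1$. The roots $h+e_i$ give a rectangular grid whose outermost lines bound a square. The root $e_1-e_2$ gives one diagonal of the square, and in case (b) the root $e_1+e_2$ gives the other. Every bounded cell must be a triangle.

(a) Consider the grid rectangle at a corner of the square not on the diagonal. The diagonal can cut it into triangles only if it is the whole square. Hence $L\cap\Pi_i=\{p,q\}$. The flat $F$ is irreducible. If $p-q$ were not a root, all its roots would lie in $\operatorname{span}(p+e_1,p+e_2)\cup\operatorname{span}(q+e_1,q+e_2)$, contradicting Lemma 2(c).

(b) Symmetry of $P_0$ gives $q=-p$. Scale the square to $[-1,1]^2$. If the assertion fails, we may assume that the last interior vertical grid line is $y_1=c$, with $0<c<1$. For generic $\eta$ with $|\eta|<c$, the segment $(c,1)\times\{\eta\}$ meets no line. Its cell is bounded and has two parallel sides, a contradiction. ∎

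## 6. Proofs of Theorems A and C

*Proof of Theorem A.* Choose a root $\alpha$ and a vertex of $\mathcal R(\alpha)$, and apply Propositions 5 and 6.

**At most two legs.** We construct a double frame. If there is one leg, take $\{\alpha\}$ and that leg as the two parts of the basis. If there are two, let $P_1$ be a simplex. Take the vertices of $\alpha+P_1$ as one part and the second leg as the other. In either case $P$ lies in the nonnegative orthant, so Proposition 5 shows that this is a double frame.

Since $d\ge9$, repeated use of Proposition 12 gives a double frame of type $(1,d-1)$. Regard it as a single frame with $|N|=d-1\ge8$, $\dim Z_0=1$ and $P_0=[p,q]$. By Proposition 11, we may assume that it is thin or signed.

If it is thin, Lemma 13(a) shows that the roots are
$$p-q,\qquad e_i+p,\qquad e_i+q,\qquad e_i-e_j.$$
These are the differences of the $d+1$ affinely independent points $-p,-q,e_i$. So $\mathcal A\cong\mathcal A(A_d)$.

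If it is signed, Lemma 13(b) shows that the roots are $p$, the $e_i\pm p$, the $e_i\pm e_j$, and some of the $e_i$. So $\mathcal A\cong\mathcal A_d^k$ for some $k$.

**Three legs.** By Proposition 6, $n_1=2$, $n_2\le3$ and $n_3=d-n_2\ge6$. Let $Z_0$ be the span of the first two legs, and let the $e_i$ be the vertices of $\alpha+P_3$. This is a single frame to which Proposition 11 applies. Its polytope $P_0$ is the product of a segment and a simplex with $n_2$ vertices.

Since $P_0$ is not complete, Lemma 13(a) shows that the frame is not thin. We may therefore assume it is signed. Then $P_0$ is centrally symmetric, which forces $n_2=2$. So $P_0$ is a parallelogram with vertices $\pm p,\pm q$, and the roots of $Z_0$ are $p\pm q$.

Dividing by either root of $Z_0$ gives another signed frame. By Lemma 13(b), applied to both quotients, each point of $\Pi_i$ is a vertex, an edge midpoint or the centre of $P_0$. Lemma 13(a) excludes the edge midpoints. The roots are therefore
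$$p\pm q,\qquad e_i\pm p,\qquad e_i\pm q,\qquad e_i\pm e_j,$$
together with some of the $e_i$. Again $\mathcal A\cong\mathcal A_d^k$ for some $k$.

Finally, the listed arrangements have $d(d+1)/2$ and $d(d-1)+k$ hyperplanes respectively, so no two are isomorphic. ∎

*Proof of Theorem C.* Rank one is trivial. Otherwise take a root $\alpha$ with kernel $H$, and use the tree $(*)$. With at most two legs it is a path. With three legs, Proposition 6 gives $(n_1,n_2,n_3)=(2,2,n)$ or $(2,3,n)$. The first is the tree $D_d$. The three-leg case of the preceding proof, which applies to any $\alpha$, excludes the second when $n\ge6$. The remaining values $n=3,4,5$ give $E_6,E_7,E_8$. ∎
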